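# Smooth energy-minimizing unit vector fields in convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^3$ be a smooth uniformly convex domain, for example a ball, and let $g:\partial\Omega\to S^2$ be smooth of degree zero. We prove that the infimum of the Dirichlet energy over continuous extensions of $g$ is attained by a smooth harmonic map. We also prove that every minimizer of the Bethuel–Brezis–Coron relaxed energy is smooth up to the boundary. This answers Schoen's question on smooth harmonic extensions and, for smooth data, Brezis's Open Problems 4.2–4.4.

## 1. Introduction

Majumdar, Robbins and Zyskin [12] estimate the one-constant energy $\int|\nabla u|^2$ of a nematic liquid crystal over topological classes of continuous unit vector fields. They observe that energy can concentrate along lines as the infimum is approached. Whether the infimum is attained is left open (see also [13]). The basic case of this question, with Dirichlet data on a ball, has been open since the 1980s. We settle that case.

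Let $\Omega\subset\mathbb R^3$ be a bounded convex domain whose boundary is smooth with positive principal curvatures. Let $g\in C^\infty(\partial\Omega;S^2)$ have degree zero. Let $H^1_g$ be the set of maps in $H^1(\Omega;S^2)$ with trace $g$, and put $\mathcal C_g=H^1_g\cap C^0(\overline\Omega)$. Smooth maps are $H^1$-dense in $\mathcal C_g$. The *relaxed energy* of $u\in H^1_g$ is
$$F(u)=\inf\Big\{\liminf_k\int_\Omega|\nabla u_k|^2:\ u_k\in\mathcal C_g,\ u_k\rightharpoonup u\Big\}.$$
Bethuel, Brezis and Coron [2] proved that
$$F(u)=\int_\Omega|\nabla u|^2+8\pi L(u),\qquad L(u)=\frac1{4\pi}\sup_{|\nabla\xi|\le1}\Big(\int_\Omega J(u)\cdot\nabla\xi-\int_{\partial\Omega}\xi\operatorname{Jac}g\Big).\tag{1.1}$$
Here $J(u)$ is the vector field dual to the pulled-back area form, and $L(u)$ is the minimal connection of Brezis, Coron and Lieb [4].

**Theorem.**

**(A)** *The infimum of $\int_\Omega|\nabla u|^2$ over $\mathcal C_g$ is attained by a map $u\in C^\infty(\overline\Omega;S^2)$. In particular, $g$ has a smooth harmonic extension.*

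**(B)** *Every minimizer $u$ of $F$ in $H^1_g$ belongs to $C^\infty(\overline\Omega;S^2)$. In particular, $L(u)=0$.*

### Previous results

The existence of a smooth harmonic extension was asked by R. Schoen. Attainment in $\mathcal C_g$, continuity of minimizers of $F$, and the vanishing of $L$ are Open Problems 4.2, 4.3 and 4.4 of Brezis [3]. The recent papers [7, 14] record these questions as open.

- For targets $S^n$ with $n\ge3$, minimizers in $H^1$ are smooth (Schoen–Uhlenbeck [15]). For $S^2$, the minimum over $H^1_g$ can be strictly below the infimum over $\mathcal C_g$ (Hardt–Lin [9]).
- The best general result on minimizers of $F$ was that their singular set is at most one-dimensional (Giaquinta–Modica–Souček [8]).
- If $8\pi$ in (1.1) is replaced by a smaller constant, minimizers have finitely many singularities (Bethuel–Brezis [1]).
- Minimizers within axially symmetric classes have finitely many singularities (Hardt–Lin–Poon [10], Dai–Wang–Wang [7]). By (B), for smooth data, those that are singular cannot be unrestricted minimizers.

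The theorem concerns Dirichlet data on uniformly convex domains. It does not cover the polyhedral cells with tangent anchoring of [12].

### Method

We lift the problem to the unit sphere of a Hilbert space and give the Hopf fibres a small weight $\varepsilon$. Enlarging the target does not change the infimum. It does let us superpose two maps in orthogonal subspaces, which gives a new comparison inequality (§2).

As $\varepsilon\to0$, energy could concentrate on a set $\Sigma$ (§3). Uniform convexity keeps $\Sigma$ away from the boundary (§4). Superposing a minimizer with its deformations then bounds the Coulomb self-energy of the energy density, and this forces $\Sigma=\emptyset$ (§§5–7).

Averaging over projections is in the spirit of Coron–Gulliver [6]. Lemma 5 adapts an argument of Chang–Wang–Yang [5], and the use of defect measures follows Lin [11]. A different regularization related to the Hopf lift appears in Rivière [14]. Part (A) uses only standard analysis. Part (B) also uses (1.1) and the structure theorem of [8] stated in §3.

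**Conventions.** Integrals are over $\Omega$ unless indicated otherwise. The outer normal is $\nu$, and $G(x)=1/(4\pi|x|)$. Operators carry the Hilbert–Schmidt norm.

## 2. The regularized problem

Identify $S^2$ with the rank-one orthogonal projections of $\mathbb C^2$, so that $|\nabla P|^2=\frac12|\nabla u|^2$. Since $\deg g=0$, there is a smooth $\gamma:\mathbb R^3\to S^3\subset\mathbb C^2$, constant outside a ball, such that $P_\gamma:=\gamma\gamma^*$ equals $g$ on $\partial\Omega$.

Let $\mathcal H=\ell^2(\mathbb C)\supset\mathbb C^2$, and let $\Pi_n$ be the projection onto $\mathbb C^n$. Put
$$\mathcal A=\{\psi\in H^1(\Omega;\mathcal H):|\psi|=1,\ \psi=\gamma\text{ on }\partial\Omega\}.$$
When needed, we extend $\psi$ by $\gamma$ outside $\Omega$. Define
$$P=\psi\psi^*,\quad a=\operatorname{Im}\langle\psi,\nabla\psi\rangle,\quad D\psi=\nabla\psi-ia\psi,\quad e=|D\psi|^2,\quad b=\operatorname{curl}a .$$
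Then $|\nabla\psi|^2=e+|a|^2$ and $|\nabla P|^2=2e$. In distributions, $\partial_ja_k-\partial_ka_j=2\operatorname{Im}\langle D_j\psi,D_k\psi\rangle$. Hence
$$|b|\le e.\tag{2.1}$$

Set $m=\frac14\inf_{\mathcal C_g}\int|\nabla u|^2$. Both $\Omega$ and $\partial\Omega$ are simply connected and $\Omega$ is contractible, so every smooth $u\in\mathcal C_g$ has a smooth lift in $\mathcal A$. For that lift, $e=\frac14|\nabla u|^2$.

**Lemma 1.** *Let $\psi:\overline\Omega\to S^{2n-1}\subset\mathbb C^n$ be Lipschitz, with $\psi\psi^*=g$ on $\partial\Omega$. There is a random Lipschitz map $u\in\mathcal C_g$ such that, a.e. in $\Omega$,*
$$\mathbb E|\nabla u|^2\le4e,\qquad \mathbb E|\nabla u|^{7/2}\le Ce^{7/4},$$
*where $C$ is independent of $n$. Moreover, $\inf_{\mathcal A}\int e=m$.*

*Proof.* Take a vector $\xi\in\mathbb C^2$ and a $2\times(n-2)$ matrix $M$, all of whose entries are independent standard complex Gaussians. For $z=(z',z'')\in\mathbb C^2\times\mathbb C^{n-2}$, put $\Lambda z=|\xi|z'+Mz''$.

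The law of $Mz''$ is unitarily invariant. So replacing $|\xi|z'$ by $|z'|\xi$ does not change the law of $|\Lambda z|$, which is therefore the law of $|\xi||z|$. Consequently
$$\mathbb E\log|\Lambda z|=\log|z|+c,\qquad \mathbb E|\Lambda z|^q=c_q|z|^q\quad(q>-4).$$
Almost surely $\int|\Lambda\psi|^{-3}<\infty$, and so the Lipschitz map $\Lambda\psi$ has no zero in $\overline\Omega$. Let $u$ be the projection onto the line it spans. Then $u=g$ on $\partial\Omega$.

At a point of differentiability, put $Z=\Lambda\psi$ and $Y=\Lambda D_j\psi$. Then $\frac14|\partial_ju|^2=|Z\wedge Y|^2/|Z|^4$. By subharmonicity, the mean of $\log|Z+tY|^2-\log|Z|^2$ over the circle $|t|=s$ is nonnegative. It equals $s^2|Z\wedge Y|^2/|Z|^4+o(s^2)$, and its expectation is $\log(1+s^2|D_j\psi|^2)$. Fatou's lemma gives the first inequality. The second follows from $|\partial_ju|\le2|Y|/|Z|$ and Hölder's inequality.

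In particular, $\int e\ge m$ for such $\psi$. Given any $\psi\in\mathcal A$, choose smooth maps $z_k\to\psi$ in $H^1$, with values in $\mathbb C^{n_k}$ and equal to $\gamma$ near $\partial\Omega$. Choose $\chi\in C_c^\infty(\mathbb R)$ with $\chi(0)=1$ and $\chi(1)=0$. The normalizations of $(z_k,\chi(|z_k|^2))$ converge in $H^1$ to $(\psi,0)$. Thus $\int e\ge m$ on all of $\mathcal A$. Smooth lifts give the reverse inequality for the infimum. ∎

**Lemma 2.** *Let $\psi_k\in\mathcal A$ satisfy $\sup_k\int e_k<\infty$. After composing each $\psi_k$ with a linear isometry fixing $\mathbb C^2$, the sequence $P_k$ is precompact in $L^2$. So is $\psi_k$, if it is bounded in $H^1$.*

*Proof.* Cut $\Omega$ into convex cells by the dyadic grid of side $2^{-l}$. Poincaré's inequality gives a point $x_i$ in each cell such that
$$\sum_i\int_{\text{cell}_i}|P_k-P_k(x_i)|^2\le C4^{-l}.$$
The integrand equals $2\operatorname{dist}(\psi_k,\mathbb C\psi_k(x_i))^2$. Apply Gram–Schmidt to the basis of $\mathbb C^2$ followed by the vectors $\psi_k(x_i)$, in order of increasing $l$. In the resulting coordinates, $\|(1-\Pi_n)\psi_k\|_{L^2}\to0$ as $n\to\infty$, uniformly in $k$. Rellich's theorem finishes the proof. ∎

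For $0\le\varepsilon<1$, define
$$h_{jk}=\operatorname{Re}\langle D_j\psi,D_k\psi\rangle+\varepsilon a_ja_k,\qquad f=\operatorname{tr}h=e+\varepsilon|a|^2,\qquad T=fI-2h,\qquad E_\varepsilon=\int f.$$
Note that $h\ge0$ and $\operatorname{tr}T=f$. For $\varepsilon>0$, Lemma 2 and lower semicontinuity give a minimizer $\psi_\varepsilon$ of $E_\varepsilon$ in $\mathcal A$. By Lemma 1,
$$E_\varepsilon(\psi_\varepsilon)\to m,\qquad \varepsilon\int|a_\varepsilon|^2\to0\qquad(\varepsilon\to0).\tag{2.2}$$

**Lemma 3.** *Let $\psi=\psi_\varepsilon$ and $j=[\nabla P,P]+2i\varepsilon aP$. Then, in $\Omega$,*
$$\operatorname{div}a=0,\quad\operatorname{div}T=0,\quad\operatorname{div}j=0,\quad\nabla P=[j,P],\quad|j|^2\le4f.\tag{2.3}$$
*Let $\tilde\psi\in\mathcal A$, and let $\tau:\overline\Omega\to(0,1)$ be smooth and constant on $\partial\Omega$. Then*
$$\int\tau(\tilde f-f)+\frac{|\nabla\tau|^2}{4\tau(1-\tau)}+(1-\varepsilon)\tau(1-\tau)|\tilde a-a|^2\ \ge0.\tag{2.4}$$

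*Proof.* The first two equations come from the phase variations $e^{is\xi}\psi$, $\xi\in C_c^\infty(\Omega)$, and from inner variations. For $\Xi$ skew-Hermitian of finite rank, the variation $e^{s\xi\Xi}\psi$ gives
$$\int\nabla\xi\cdot\operatorname{Re}\langle D\psi+i\varepsilon a\psi,\Xi\psi\rangle=0,$$
which is $\operatorname{div}j=0$. The last two statements in (2.3) are algebraic.

Put $\Psi=(\sqrt{1-\tau}\,\psi,\sqrt\tau\,\tilde\psi)\in\mathcal H\oplus\mathcal H$. Since $\tau$ is constant on $\partial\Omega$, a fixed unitary map $\mathcal H\oplus\mathcal H\to\mathcal H$ takes $\Psi$ into $\mathcal A$. We have
$$|\nabla\Psi|^2=(1-\tau)|\nabla\psi|^2+\tau|\nabla\tilde\psi|^2+\frac{|\nabla\tau|^2}{4\tau(1-\tau)},\qquad a(\Psi)=(1-\tau)a+\tau\tilde a .$$
Since $f=|\nabla\psi|^2-(1-\varepsilon)|a|^2$, the left side of (2.4) is $E_\varepsilon(\Psi)-E_\varepsilon(\psi)$. ∎

## 3. The concentration set

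In §§3–4 we treat two kinds of sequence together.

- **Case I:** $\psi_k=\psi_{\varepsilon_k}$ with $\varepsilon_k\downarrow0$.
- **Case II**, used only for (B): $\varepsilon_k=0$, and $\psi_k\in\mathcal A$ lifts a smooth minimizing sequence $u_k\in\mathcal C_g$ with $u_k\rightharpoonup u$.

In both cases $E_{\varepsilon_k}(\psi_k)-\inf_{\mathcal A}E_{\varepsilon_k}\to0$. Pass to a subsequence, using Lemma 2 in Case I, so that

- $P_k\to P$ in $L^2$ and weakly in $H^1$;
- $h_k1_\Omega\,dx\rightharpoonup\mathfrak h$ as measures;
- $\sqrt{f_k}\,1_\Omega\rightharpoonup\kappa$ in $L^2$.

Put $\mu=\operatorname{tr}\mathfrak h$ and $\mathsf T=\mu I-2\mathfrak h$. Then $\mu$ has mass $m$, and on $\Omega$ it dominates both $\kappa^2dx$ and $\frac12|\nabla P|^2dx$.

The limit satisfies $\operatorname{div}j=0$ and $\nabla P=[j,P]$, with $j=[\nabla P,P]$. In Case I this follows from (2.2) and (2.3). In Case II it follows because the first variation along $e^{s\xi\Xi}\psi_k$ tends to zero.

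In Case II we use the following theorem of [8], applied to $u_k$ extended by $P_\gamma$:

> Along a subsequence, $J(u_k)dx\rightharpoonup J(u)dx+4\pi\mathcal L$ on $\overline\Omega$, where $\mathcal L$ is an integer-multiplicity rectifiable 1-current. Moreover, the limit of $|\nabla u_k|^2dx$ dominates $|\nabla u|^2dx+8\pi\|\mathcal L\|$.

Since $\operatorname{div}J(u_k)=0$, we have $L(u)\le\mathbf M(\mathcal L)$, where $\mathbf M$ denotes mass. Since $F(u)\ge4m$, formula (1.1) forces
$$4\mu=|\nabla u|^21_\Omega\,dx+8\pi\|\mathcal L\|\qquad\text{(Case II)}.\tag{3.1}$$

**Lemma 4.** *If $X\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $X\cdot\nu\ge0$ on $\partial\Omega$, then*
$$\int_{\mathbb R^3}\nabla X:d\mathsf T\le C\int_{\mathbb R^3}(\kappa+1)(|X|+|\nabla X|).\tag{3.2}$$
*For balls centred at $x_0\in\overline\Omega$ and $0<\rho<r\le1$,*
$$\frac{\mu(B_\rho)}\rho+2\int_{B_r\setminus B_\rho}\frac{d\mathfrak h(x-x_0,x-x_0)}{|x-x_0|^3}\le\frac{\mu(B_r)}r+Cr^{1/2}.\tag{3.3}$$
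*Both inequalities also hold for each $\psi_\varepsilon$, with $\mathfrak h=h1_\Omega dx$, $\kappa=\sqrt f\,1_\Omega$, and $C$ independent of $\varepsilon$.*

*Proof.* For $s\ge0$, the flow $\Phi_s$ of $X$ maps $\mathbb R^3\setminus\Omega$ into itself. Let $R(x)\in SU(2)$ have first column $\gamma(x)$, and let it act trivially on $(\mathbb C^2)^\perp$. Put $S_s=R\,(R\circ\Phi_s)^{-1}$. For $\psi\in\mathcal A$, the map $\tilde\psi=S_s(\psi\circ\Phi_s)$ equals $\gamma$ outside $\Omega$. We have
$$\int_{\mathbb R^3}f(\psi\circ\Phi_s)=\int_{\mathbb R^3}(f-sT:\nabla X)+O(s^2),$$
$$\tilde f^{1/2}\le f(\psi\circ\Phi_s)^{1/2}+|\nabla S_s|,\qquad|\nabla S_s|\le Cs(|X|+|\nabla X|)+O(s^2).$$
Compare the energies of $\psi_k$ and $\tilde\psi_k$. Letting $k\to\infty$ and then $s\downarrow0$ gives (3.2). The same comparison applies to a single minimizer $\psi_\varepsilon$.

For (3.3), take $x_0=0$. By convexity, $x\cdot\nu\ge0$. Apply (3.2) to smooth radial approximations of
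$$X=\big(1/\max(|x|,\rho)-1/r\big)_+\,x .$$
The right side is at most $C\int_{B_r}(\kappa+1)/|x|\le Cr^{1/2}$. ∎

**Lemma 5.** *There is $\delta_1>0$ with the following property. Let $P\in H^1(\Omega)$ take values in the rank-one projections, with trace $g$. Suppose $\nabla P=[j,P]$, where $j\in L^2$ and $\operatorname{div}j=0$. Put $Q=(P-P_\gamma)1_\Omega$. Let $r\le1$, and suppose that $\int_{B_s(y)\cap\Omega}|j|^2\le\delta_1s$ whenever $B_s(y)\subset B_r(x)$. Then*
$$[Q]_{C^{0,3/4}(B_{r/2}(x))}\le Cr^{-3/4},\qquad\int_{B_s(y)}|\nabla Q|^2\le Cs\,(s/r)^{3/2}\quad\text{if }B_s(y)\subset B_{r/4}(x).\tag{3.4}$$

*Proof.* Let $M(y,s)$ be the supremum of the mean oscillations of $Q$ over balls contained in $B_s(y)$. Suppose $B_{2s}(y)\subset B_r(x)$. Put $U=B_s(y)\cap\Omega$ and $c=Q_{B_s(y)}+P_\gamma(y)$, where $Q_{B_s(y)}$ is the mean. Solve
$$\Delta w=\Delta Q=\operatorname{div}\big([j,P-c]-\nabla P_\gamma\big),\qquad w\in H^1_0(U).$$

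Since $U$ is convex, a slab barrier and interior estimates give $\|\nabla v\|_\infty\le Cs\|\Delta v\|_\infty$ for $v\in H^1_0(U)$. This passes to Hilbert-valued $v$ by composing with linear functionals. By duality and the John–Nirenberg inequality,
$$s^{-3}\int_U|w|\le Cs^{-2}\int_U(|j||P-c|+1)\le C\sqrt{\delta_1}\,M(y,2s)+Cs .$$

The function $Q-w$ is harmonic in $U$ and vanishes on $B_s(y)\setminus\Omega$. Its Lipschitz constant on $B_{s/4}(y)$ is at most $C/s$ times its mean oscillation on $B_s(y)$. If $B_{s/2}(y)\subset\Omega$, this is the interior estimate. Otherwise $|B_s(y)\setminus\Omega|\ge cs^3$, so the mean oscillation controls the mean of the subharmonic function $|Q-w|$. Barriers at supporting planes then give the bound.

Combining these estimates gives, for $\theta\le1/4$ and $B_{3s}(y)\subset B_r(x)$,
$$M(y,\theta s)\le C(\theta+\theta^{-3}\sqrt{\delta_1})\,M(y,3s)+C_\theta s .$$
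Choose $\theta$ and then $\delta_1$ so that the coefficient is at most $(\theta/3)^{7/8}$. Iteration and Campanato's theorem give the Hölder bound.

Next, $\Delta P=[j,\nabla P]$. Let $\xi$ be a cutoff and $c$ a bounded constant, with $c=0$ if $\operatorname{supp}\xi\not\subset\Omega$. Testing with $\xi^2(Q-c)$ and using Young's inequality gives
$$\int\xi^2|\nabla Q|^2\le C\int|\nabla\xi|^2|Q-c|^2+C\int\xi^2\big(|Q-c|^2|j|^2+1\big).\tag{3.5}$$
Taking $\xi$ supported in $B_{2s}(y)$ and using the Hölder bound proves the second estimate. ∎

Call $B_r(x)$ *good* if $r\le r_0$ and $\mu(\overline B_r(x))<\delta_0r$. Here $x$ is any point of $\mathbb R^3$.

**Lemma 6.** *The constants $\delta_0,r_0>0$ can be chosen so that the following holds on every good ball $B_r(x)$. The hypothesis of Lemma 5 holds on $B_{r/8}(x)$ for $P$, and in Case I also for $P_k$ with $k$ large. Moreover, $\mu=\frac12|\nabla P|^21_\Omega\,dx$ on $B_{r/32}(x)$.*

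*Proof.* Choose $\delta_0\le\min(\delta_1/20,1)$ and then $r_0$ small. By (3.3), $\mu(B_s(y))\le5\delta_0s$ whenever $B_s(y)\subset B_{r/8}(x)$. In Case I the same holds for $f_k1_\Omega dx$ when $k$ is large. This proves the first assertion.

In Case I, (3.4) gives $P_k\to P$ uniformly on $B_{r/16}(x)\cap\Omega$. Also $\Delta P_k$ is bounded in $L^1$. Testing $\Delta(P_k-P)$ with $\xi^2(P_k-P)$ gives strong $H^1$ convergence on $B_{r/32}(x)\cap\Omega$. Now use (2.2).

In Case II, $\lim_{s\to0}\|\mathcal L\|(B_s(y))/s\ge2$ for $\|\mathcal L\|$-a.e. $y$. So $\mathcal L=0$ on $B_{r/8}(x)$, and (3.1) gives the claim. ∎

By (3.3), the density $\Theta(x)=\lim_{r\to0}\mu(B_r(x))/r$ exists and is upper semicontinuous on $\overline\Omega$. Hence
$$\Sigma=\{x\in\overline\Omega:\Theta(x)\ge\delta_0\}$$
is compact. Every point outside $\Sigma$ is the centre of a good ball.

## 4. No concentration at the boundary

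**Proposition 7.** *In both cases, $\Sigma\cap\partial\Omega=\emptyset$.*

*Proof.* Suppose $0\in\Sigma\cap\partial\Omega$ and $\Omega\subset\{x_3>0\}$. Uniform convexity gives $x_3\ge c|x|^2$ on $\overline\Omega$. Put
$$\alpha(r)=r^{-2}\int_{B_r}x_3\,d\mu,\qquad\beta(r)=r+\sum_{l\ge0}2^{-l}\alpha(2^lr).$$
The function $\alpha$ is bounded. Since $\mu(B_r\setminus B_{r/2})/r\to\Theta(0)/2>0$,
$$\alpha(r)\ge cr\quad\text{for small }r.\tag{4.1}$$
We shall contradict this by proving $\alpha(r)=O(r^{3/2})$.

**Step 1: blow-ups.** Given $r_i\to0$, let $\Omega^i=\Omega/r_i$ and $\mu_i(A)=\mu(r_iA)/r_i$. Define $\mathfrak h_i$ and $\mathsf T_i$ in the same way, and put $\kappa_i=r_i\kappa(r_i\,\cdot)$. Pass to a subsequence with limits $\mu_\infty,\mathfrak h_\infty,\mathsf T_\infty$.

By (3.3), $\mu_\infty(B_s)=\Theta(0)s$ and $\mathfrak h_\infty(x,x)=0$. Since $\mathfrak h_\infty\ge0$, it follows that $\mathsf T_\infty x=x\mu_\infty$. If $X$ is supported in $B_R$ and $X\cdot\nu\ge0$ on $\partial\Omega^i$, then (3.2) becomes
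$$\int_{\mathbb R^3}\nabla X:d\mathsf T_i\le C_R\|X\|_{C^1}\big(r_i\|\kappa_i\|_{L^1(B_R)}+r_i^2\big).\tag{4.2}$$

Take $X=-\xi(|x|)e_3$, with $\xi\ge0$ nonincreasing. In the limit, $\int|\xi'|\,x_3|x|^{-1}d\mu_\infty\le0$. So $\mu_\infty$ is supported in $\{x_3=0\}$. As the sequence was arbitrary, $\alpha(r)\to0$ and $\beta(r)\to0$ as $r\to0$. Since $\kappa_i^2dx\le\mu_i$, we also get $\kappa_i\to0$ in $L^1_{\rm loc}$. Thus the right side of (4.2) is $o(r_i)$.

Now take $X=\phi x$ with $\phi\ge0$. This gives $\int(\phi+x\cdot\nabla\phi)\,d\mu_\infty\le0$. Equality holds for radial $\phi$. Every $\phi$ is dominated by a radial one, so equality always holds. Hence $\mu_\infty=dt\otimes\lambda$ in polar coordinates.

Let $\Gamma\subset\{x_3=0\}$ consist of $0$ and the finitely many rays over atoms of $\lambda$ of mass at least $\delta_0/4$. For $x\notin\Gamma$ there is $s>0$ such that $B_{r_is}(r_ix)$ is good for all large $i$.

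**Step 2: energy away from $\Gamma$.** We claim that for each compact $K$ disjoint from $\Gamma$, and all large $i$,
$$\mu_i(K)\le C_K\,\beta(r_i)^{6/5}.\tag{4.3}$$

We have $|\Delta Q|\le C(|\nabla P|^2+1)$. The Green function of $\Omega$ is bounded by the Green function $G_+$ of the half-space, and
$$\int_{B_r\cap\{x_3>0\}}G_+(x,y)\,dx\le Cr\,y_3\min(1,r^3/|y|^3).$$
Therefore $r^{-3}\int_{B_r}|Q|\le C\beta(r)$. Since $\beta(2r)\le2\beta(r)$, the functions $Q_i=Q(r_i\,\cdot)$ satisfy $\|Q_i\|_{L^1(B_R)}\le C_R\beta(r_i)$.

Near a point outside $\Gamma$, Lemmas 5 and 6 bound $Q_i$ in $C^{0,3/4}$. Interpolation gives $|Q_i|\le C\beta(r_i)^{1/5}$ there, and so $\int|Q_i|^2\le C\beta(r_i)^{6/5}$ locally. Rescale (3.5), with $c=0$ and $|j|=|\nabla P|$. The term $|Q_i|^2|\nabla Q_i|^2$ can be absorbed on the left. Hence, locally,
$$\int|\nabla Q_i|^2\le C\beta(r_i)^{6/5}+Cr_i^2.$$
Lemma 6 now gives (4.3).

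**Step 3.** *There is no sequence $r_i\to0$ such that, with $\alpha_i=\alpha(r_i)$,*
$$\sup_{s\le4r_i}\alpha(s)\le C\alpha_i\qquad\text{and}\qquad\beta(r_i)^{6/5}=o(\alpha_i).\tag{4.4}$$

Suppose there is one. Along a subsequence, $x_3\mathsf T_i/\alpha_i$ converges in $B_4$ to a matrix-valued measure $\mathsf S$. Its trace is $\vartheta=\lim x_3\mu_i/\alpha_i\ge0$. By (4.3) and (4.4),
$$\vartheta(\overline B_1)\ge1,\qquad|\mathsf S|(B_s)\le Cs^2,\qquad\operatorname{supp}\mathsf S\subset\Gamma .$$

Let $X\in C_c^\infty(B_4)$ satisfy $X\cdot\nu\ge-Cr_i^2$ on $\partial\Omega^i$. Then
$$\limsup_i\ \alpha_i^{-1}\int_{\mathbb R^3}\nabla X:d\mathsf T_i\le0.\tag{4.5}$$
To see this, add to $X$ a cutoff of $-C'r_i^2e_3$ and use (4.1) and (4.2).

On $\partial\Omega^i\cap B_4$ we have $x_3=O(r_i)$ and $\nu=-e_3+O(r_i)$. Let $\eta(x_3)\ge0$ be a cutoff in $(-1,1)$ equal to $1$ near $0$. Let $\chi(x_1,x_2)\ge0$ be smooth and supported in the disc of radius $3$. Then (4.5) applies to
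$$X=\pm\eta\,x_3^2\chi\,e_3\qquad\text{and}\qquad X=\eta\,(x_3\nabla\chi-\chi e_3).$$
Terms containing $\eta'$ vanish in the limit, by (4.3) and (4.4). For the second field, the terms containing $\mathsf T_{13}$ and $\mathsf T_{23}$ cancel. We obtain
$$\mathsf S_{33}=0,\qquad\int\nabla^2\chi:d\mathsf S\le0.\tag{4.6}$$

Near an open ray of $\Gamma$, use planar coordinates $t$ along the ray and $n$ across it. Insert $\chi=s^2\chi_0(t)\chi_1(n/s)$, with $\chi_0,\chi_1\ge0$ and $\chi_1''(0)=\pm1$. Letting $s\to0$ gives $\mathsf S_{nn}=0$. Hence $\mathsf S_{tt}=\vartheta$ on each ray.

Finally insert $\chi=(2-|(x_1,x_2)|)_+^3$, smoothed within distance $s$ of the origin so that its Hessian is $O(1/s)$ there. A radial function has no mixed $tn$ derivative on a ray. So (4.6) gives
$$6\int_{B_2\setminus B_s}(2-|x|)\,d\vartheta\le Cs^{-1}|\mathsf S|(B_s)\le Cs .$$
Thus $\vartheta(B_2)=0$, contradicting $\vartheta(\overline B_1)\ge1$.

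**Step 4.** Let $p>0$, and suppose $\alpha(r)/r^p$ is unbounded as $r\to0$. Choose $r_i$ at which $\alpha(r)/(r^p+1/i)$ is at least half its supremum over $r>0$. Then $r_i\to0$, and
$$\alpha(s)\le2\alpha_i\max(1,(s/r_i)^p)\quad\text{for all }s>0.$$
So the first condition in (4.4) holds.

For $p=9/10$, this bound and (4.1) give $\beta(r_i)\le C\alpha_i$. Since $\alpha_i\to0$, the second condition in (4.4) also holds, contrary to Step 3. Hence $\alpha(r)=O(r^{9/10})$, and so $\beta(r)=O(r^{9/10})$.

It follows that $\beta(r)^{6/5}=o(r)$. By (4.1), the second condition in (4.4) now holds along every sequence. Taking $p=3/2$ and applying Step 3 again gives $\alpha(r)=O(r^{3/2})$, which contradicts (4.1). ∎

## 5. Uniform estimates near the boundary

In §§5–7 we are in Case I. We take $k$ large and drop it from the notation. Put $\Omega_t=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>td\}$, with $d\in(0,1)$ so small that $\Omega_8$ is nonempty and contains $\Sigma$. Fix cutoffs with values in $[0,1]$:
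$$\zeta\in C_c^\infty(\Omega_1),\ \ \zeta=1\text{ on }\Omega_2;\qquad\varphi_0\in C_c^\infty(\Omega_2),\ \ \varphi_0=1\text{ on }\Omega_3 .$$
Define
$$V=G*(\zeta f)\ge0,\qquad N=\int\zeta fV=\int_{\mathbb R^3}|\nabla V|^2\in[0,\infty].$$
We claim that, with $C$ independent of $k$,
$$f+|a|\le C\ \text{ on }\Omega_1\setminus\Omega_6,\qquad V+|\nabla V|\le C\ \text{ on }\mathbb R^3\setminus\Omega_5,\qquad\int|a|^2\le C(1+N).\tag{5.1}$$

By Lemmas 5 and 6, for all $y$ and $s$,
$$\int_{B_s(y)\cap(\Omega\setminus\Omega_8)}e\le Cs^{5/2}.\tag{5.2}$$
Let $a_\gamma,b_\gamma$ be the fields associated with $\gamma$. The field $a-a_\gamma$ vanishes outside $\Omega$. Its Helmholtz decomposition on $\mathbb R^3$ is
$$a-a_\gamma=\hat a+\nabla\chi,\qquad\hat a=\operatorname{curl}G*(b-b_\gamma).$$

By (2.1) and (5.2), $|\hat a|\le C$ outside $\Omega_7$. Outside $\Omega$ we have $\nabla\chi=-\hat a$, so $\chi|_{\partial\Omega}$ is uniformly Lipschitz. Inside $\Omega$ we have $\Delta\chi=-\operatorname{div}a_\gamma$. Therefore $\nabla\chi$ is uniformly bounded in $L^2(\Omega)$ and in $L^\infty(\Omega_{1/2})$.

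It follows that $|a|\le C$ on $\Omega_{1/2}\setminus\Omega_7$, so $f$ also satisfies the bound (5.2) there. Since $|\Delta P|\le Cf$, the gradient estimate for Newtonian potentials bounds $\nabla P$ on $\Omega_1\setminus\Omega_6$. This proves the first assertion of (5.1), and the second follows from it.

For the third, (2.1) gives
$$\|\hat a\|_{L^2}^2\le C+C\iint_{\Omega\times\Omega}e(x)e(y)G(x-y).$$
Now $e\le\zeta f+e1_{\Omega\setminus\Omega_2}$, and the last term has bounded potential by (5.2). This proves (5.1).

We record two consequences. First, $\nabla^2V\in L^2(\mathbb R^3\setminus\Omega_5)$. Second, $a\in H^1_{\rm loc}(\Omega_1\setminus\overline\Omega_6)$, because $a$ is divergence free with bounded curl there.

## 6. Higher integrability for fixed $\varepsilon$

**Lemma 8.** *We have $\zeta f\in L^2$. Consequently $N<\infty$, $V\in H^2_{\rm loc}(\mathbb R^3)$, and $a\in H^1_{\rm loc}(\Omega_2)$.*

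*Proof.* In this proof only, constants may depend on $k$. Write $\delta_yv=v-v(\cdot+y)$.

For small $y\in\mathbb R^3$, put $\tilde\psi(x)=\psi(x+\varphi_0(x)y)$ and $U=\delta_yV$. On $\Omega_3$ we have $\Delta U=\tilde f-f$ and $a-\tilde a=\delta_ya$. By a change of variables, $E_\varepsilon(\tilde\psi)$ is smooth in $y$. It is minimal at $y=0$, so $\int(\tilde f-f)\le C|y|^2$.

Let $\sigma(t)=(1+e^{-2t})^{-1}$, so that $\sigma'=2\sigma(1-\sigma)$. Let $\eta\in C_c^\infty(\Omega_3)$ equal $1$ on $\Omega_4$, and let $U_n$ be mollifications of $U$. Fix $t\in\mathbb R$ and use $\tau=\sigma(\eta U_n+t)$ in (2.4).

The function $\tau-\sigma(t)$ is bounded by $1$ and supported in $\operatorname{supp}\eta$, where $\Delta U_n\to\tilde f-f$ in $L^1$. Hence
$$\int\tau(\tilde f-f)\le C\sigma(t)|y|^2-\int\nabla\tau\cdot\nabla U_n+o(1)\qquad(n\to\infty).$$
So (2.4) gives
$$\int\sigma'(\eta U_n+t)\Big(2\nabla(\eta U_n)\cdot\nabla U_n-|\nabla(\eta U_n)|^2-(1-\varepsilon)|\tilde a-a|^2\Big)\le C\sigma(t)|y|^2+o(1).$$

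On $\Omega\setminus\Omega_4$, the estimates of §5 show that $U_n$ is bounded and that $\|U_n\|_{H^1}+\|\tilde a-a\|_{L^2}\le C|y|$. That region therefore contributes $O(\sigma(t)|y|^2)$. Fatou's lemma gives
$$\int_{\Omega_4}\sigma'(U+t)\big(|\nabla U|^2-(1-\varepsilon)|\delta_ya|^2\big)\le C\sigma(t)|y|^2 .$$
Since $a\in L^2$, we may integrate over $t<0$:
$$\int_{\Omega_4}\sigma(U)\big(|\nabla U|^2-(1-\varepsilon)|\delta_ya|^2\big)\le C|y|^2.\tag{6.1}$$

Apply (6.1) to $-y$ and use $(\delta_{-y}v)(x+y)=-\delta_yv(x)$. This gives (6.1) with $\sigma(-U)$ in place of $\sigma(U)$. By §5, the shift of the domain costs only $O(|y|^2)$. Add the two inequalities, using $\sigma(U)+\sigma(-U)=1$. Since $\nabla^2V\in L^2(\mathbb R^3\setminus\Omega_5)$, we get
$$\int_{\mathbb R^3}|\delta_y\nabla V|^2\le(1-\varepsilon)\int_{\Omega_4}|\delta_ya|^2+C|y|^2.\tag{6.2}$$

For a scalar or vector function $v$, let $\mathcal K_s(v)$ be the mean of $\|\delta_y\nabla G*v\|^2_{L^2(\mathbb R^3)}$ over $|y|=s$. Newton's theorem gives
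$$\mathcal K_s(v)=2\iint v(x)\cdot v(x')\Big(G(x-x')-\frac1{4\pi s}\Big)_+dx\,dx'$$
for $v\in C_c^\infty$. The kernel is nonnegative and $|b|\le f$. So, by mollification, $\mathcal K_s(\zeta b)\le\mathcal K_s(\zeta f)=:\mathcal K$. By (6.2), $\mathcal K$ is finite.

Since $\operatorname{div}a=0$, the field $a-\operatorname{curl}G*(\zeta b)$ is harmonic in $\Omega_2$. Its differences $\delta_y$ are therefore $O(|y|)$ on $\Omega_4$. Averaging (6.2) over $|y|=s$ yields
$$\mathcal K\le(1-\varepsilon)(\sqrt{\mathcal K}+Cs)^2+Cs^2 .$$
Since $\varepsilon>0$, we conclude that $\mathcal K_s(\zeta f)\le Cs^2$. Letting $s\to0$, Plancherel's theorem and Fatou's lemma give $\zeta f\in L^2$. The remaining assertions follow from (2.1) and elliptic regularity. ∎

## 7. No concentration in the interior

**Proposition 9.** *There is an absolute constant $C_0$ such that, for all $\varphi\in C_c^\infty(\Omega_2)$,*
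$$q(\varphi):=\int|\nabla\varphi|^2\big(C_0f+|a|^2+|\nabla V|^2\big)+T(\nabla(\varphi^2),\nabla V)\ \ge0.\tag{7.1}$$

*Proof.* Let $w\in C_c^\infty(\Omega_2;\mathbb R^3)$. Fix $l\in\{1,2,3\}$, and put $X=\varphi e_l$ and $\psi_s=\psi\circ(\mathrm{id}-sX)^{-1}$. In (2.4), take $\tilde\psi=\psi_s$ and $\tau=\tau_0(1+sw_l)^2$. Divide by $\tau_0$ and let $\tau_0\to0$. Bounding $1-\varepsilon$ by $1$, we get
$$\int(1+sw_l)^2\big(f_s-f+|a_s-a|^2\big)+s^2|\nabla w_l|^2\ge0.\tag{7.2}$$

A change of variables and $\operatorname{div}T=0$ give
$$\int(f_s-f)\le Cs^2\int f|\nabla\varphi|^2,\qquad\int w_l^2(f_s-f)=O(s),$$
where $C$ is absolute, and
$$\int w_l(f_s-f)=-s\int\big(fX\cdot\nabla w_l+w_lT:\nabla X\big)+O(s^2)=-2s\int\varphi\sum_nh_{ln}\partial_nw_l+O(s^2).$$
By Lemma 8, $(a_s-a)/s\to\varphi\,\partial_la+a_l\nabla\varphi$ in $L^2$. Using $|\nabla a|^2=|b|^2+\sum_{l,n}\partial_la_n\partial_na_l$ and $\operatorname{div}a=0$, an integration by parts gives
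$$\sum_l\int|\varphi\,\partial_la+a_l\nabla\varphi|^2=\int\varphi^2|b|^2+|\nabla\varphi|^2|a|^2 .$$
Divide (7.2) by $s^2$, let $s\to0$, and sum over $l$:
$$\int|\nabla w|^2-4\varphi\,h:\nabla w+\varphi^2|b|^2+|\nabla\varphi|^2(C_0f+|a|^2)\ge0.\tag{7.3}$$

By Lemma 8, both (7.3) and $\operatorname{div}T=0$ extend to $H^1$ test fields with compact support in $\Omega_2$. Choose $w=-\varphi\nabla V$ and put $Y=\varphi^2\nabla V$. Since $\Delta V=-f$ on $\Omega_2$,
$$\int|\nabla w|^2=\int\nabla Y:\nabla^2V+|\nabla\varphi|^2|\nabla V|^2=\int-f\operatorname{div}Y+|\nabla\varphi|^2|\nabla V|^2 .$$
Since $\operatorname{div}T=0$,
$$-4\int\varphi\,h:\nabla w=\int4h:\nabla Y-2h(\nabla(\varphi^2),\nabla V)=\int2f\operatorname{div}Y-2h(\nabla(\varphi^2),\nabla V).$$
Finally, $f\operatorname{div}Y=-\varphi^2f^2+f\,\nabla(\varphi^2)\cdot\nabla V$. So (7.3) reads
$$q(\varphi)\ge\int\varphi^2(f^2-|b|^2),$$
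and the right side is nonnegative by (2.1). ∎

**Proposition 10.** *In Case I, $\Sigma=\emptyset$.*

*Proof.* For $x_0\in\Omega$ and $0<\rho\le1$, put $\omega=(|x-x_0|^2+\rho^2)^{1/2}$. Then $|\nabla\omega|\le1$, and
$$T:\nabla^2\omega=\frac{\rho^2f+2h(x-x_0,x-x_0)}{\omega^3}\ge\frac{\rho^2f}{\omega^3}.\tag{7.4}$$
Put $I_\rho=\int\varphi_0^2\,V\,T:\nabla^2\omega$.

By (5.1), every term below that contains $\nabla\varphi_0$ is $O(1)$, uniformly in $k$, $x_0$ and $\rho$. In particular,
$$q(\varphi_0)\le C .$$
Let $q(\cdot,\cdot)$ be the bilinear form of $q$. Testing $\operatorname{div}T=0$ with $\varphi_0^2V\nabla\omega$ gives
$$q(\varphi_0,\varphi_0\omega)=\int\varphi_0^2\,T(\nabla\omega,\nabla V)+O(1)=-I_\rho+O(1).$$
Testing it with $\varphi_0^2V\,(x-x_0)$ gives
$$\int\varphi_0^2\,T(\nabla(\omega^2),\nabla V)=-2\int\varphi_0^2Vf+O(1)\le C.$$
Together with (5.1), this shows that
$$q(\varphi_0\omega)\le C(1+N).$$
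The form $q$ is nonnegative, so the Cauchy–Schwarz inequality gives
$$I_\rho\le C\sqrt{1+N}.\tag{7.5}$$

Take $\rho=1$. By (7.4) and (5.1), $N\le C+CI_1\le C\sqrt{1+N}$. Since $N$ is finite, $N\le C$ uniformly in $k$. Now (7.4) and (7.5) give, for $x_0\in\Omega_8$ and all $\rho\le d$,
$$\frac1\rho\int_{B_\rho(x_0)}Vf\le C .$$
On $B_\rho(x_0)$ we have
$$V\ge\frac1{4\pi}\int_{B_d(x_0)}\frac{f(y)\,dy}{|y-x_0|+\rho}.$$
Letting $k\to\infty$, we obtain
$$\frac{\mu(B_\rho(x_0))}\rho\int_{B_d(x_0)}\frac{d\mu(y)}{|y-x_0|+\rho}\le C .$$

Suppose $x_0\in\Sigma$. Then $\mu(B_r(x_0))\ge\delta_0r/2$ for small $r$. So the left side is at least $c\log(1/\rho)$ for small $\rho$, a contradiction. ∎

## 8. Proof of the Theorem

**(A)** Let $P$ be the limit in Case I. Then $\frac12\int|\nabla P|^2\le m$. By Proposition 10 and Lemmas 5 and 6,
$$\int_{B_s(y)\cap\Omega}|\nabla P|^2\le Cs^{5/2}\quad\text{for all }y,s.$$
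We have $|\Delta P|\le C|\nabla P|^2$, and the gradient of the Green function of $\Omega$ is $O(|x-y|^{-2})$. Hence $P$ is Lipschitz on $\overline\Omega$.

The range of $P$ is compact. So for large $n$ the rank-one projections
$$P^n=\Pi_nP\Pi_n/\operatorname{tr}(\Pi_nP)$$
are well defined and uniformly Lipschitz. They have trace $g$ on $\partial\Omega$ and converge to $P$ in $H^1$. Since $\overline\Omega$ is contractible, each has a Lipschitz lift to $S^{2n-1}$.

Lemma 1 gives random maps $u_n\in\mathcal C_g$ with
$$\mathbb E\int|\nabla u_n|^2\le4m+o(1),\qquad\mathbb E\int|\nabla u_n|^{7/2}\le C .$$
Every realization has energy at least $4m$. By Markov's inequality, we can choose realizations that are bounded in $W^{1,7/2}$ and whose energies tend to $4m$.

Since $7/2>3$, a subsequence converges uniformly and weakly to some $u\in\mathcal C_g\cap W^{1,7/2}$ of energy $4m$. This map minimizes in $\mathcal C_g$, so it solves $-\Delta u=|\nabla u|^2u$. Elliptic bootstrapping from $W^{1,7/2}$ gives $u\in C^\infty(\overline\Omega)$.

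**(B)** Let $u$ minimize $F$. Then $F(u)=4m$, and $u$ is the weak limit of a smooth minimizing sequence. So Case II applies.

By Proposition 7, $\Sigma$ is a compact subset of $\Omega$. It has finite one-dimensional Hausdorff measure, because $\Theta\ge\delta_0$ on it. Hence $\Omega\setminus\Sigma$ is connected. By Lemmas 5 and 6 and elliptic regularity, $u$ is smooth on $\overline\Omega\setminus\Sigma$ and real analytic on $\Omega\setminus\Sigma$. Also $\mathcal L$ is supported in $\Sigma$.

Let $\Omega'\Subset\Omega$ be a homothetic copy of $\Omega$ containing $\Sigma$. The measure $J(u)dx+4\pi\mathcal L$ is divergence free in $\Omega$. So $u|_{\partial\Omega'}$ has degree zero, and the minimal connection of $u$ in $\Omega'$ is at most $\mathbf M(\mathcal L)$. By (A) and (1.1) on $\Omega'$, there is a smooth map $v$ on $\overline{\Omega'}$, equal to $u$ on $\partial\Omega'$, with
$$\int_{\Omega'}|\nabla v|^2\le\int_{\Omega'}|\nabla u|^2+8\pi\mathbf M(\mathcal L).$$

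Extend $v$ by $u$ to $\Omega$. By (3.1), the result is a Lipschitz element of $\mathcal C_g$ with energy at most $4m$. It is therefore a minimizer, so it is smooth on $\overline\Omega$ and real analytic in $\Omega$. It agrees with $u$ on $\Omega\setminus\Omega'$, and hence on the connected set $\Omega\setminus\Sigma$. Thus $u=v$ almost everywhere, and $u\in C^\infty(\overline\Omega;S^2)$. ∎
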